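\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Sex}{S_{\rm ex}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\Act}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Imag}{\mathop{\mathrm{Im}}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Worldsheet Scattering in $AdS_5\times S^5$ to All Loop Orders}

\vspace{1cm}
\textbf{Abstract}\vspace{4mm}

\begin{minipage}{13cm}
We show that the light-cone Green--Schwarz string on $AdS_5\times S^5$ has an integrable quantization to all orders in worldsheet perturbation theory. The classical action is kept and only local counterterms are added. They remove particle production for any number of loops and legs, and they make the two-body S-matrix equal to the large tension expansion of the conjectured exact S-matrix with the Beisert--Eden--Staudacher phase. These conditions fix the counterterms up to field redefinitions. The only possible obstruction to the higher conservation laws is a six-leg anomaly, which vanishes by the Yang--Baxter equation.
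\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

The AdS/CFT correspondence \cite{Mal} identifies the anomalous dimensions of planar $\mathcal N=4$ super-Yang--Mills theory with the energies of a string on $AdS_5\times S^5$. The solution of this spectral problem starts from the S-matrix of the worldsheet excitations in light-cone gauge. Its matrix structure follows from the centrally extended $\mathfrak{psu}(2|2)^2$ symmetry \cite{Beisert,AFZ}, and its phase is constrained by crossing \cite{Janik}. The accepted phase was found in \cite{AFS,HL,BHL,BES} and obeys crossing at finite coupling \cite{AFd}.

This construction assumes that the quantized string is integrable. The classical string is integrable \cite{BPR}, but higher conservation laws can be anomalous, so one would like to obtain the S-matrix from the action. Klose, McLoughlin, Roiban and Zarembo \cite{KMRZ} computed the two-body amplitudes at tree level, explained the coproduct of the supercharges, and checked that a bosonic $2\to4$ amplitude vanishes. In the near-flat-space limit the two-body S-matrix was then computed at two loops \cite{KMMZ}, and three-body factorization was tested at one loop \cite{GKO}. In the full theory the one-loop amplitudes were obtained from unitarity cuts \cite{BFH,EMR} and from Feynman diagrams \cite{RSTW}. The logarithmic terms \cite{EMR} and the dispersion relation \cite{SW} were checked at two loops. An all-order argument for nonlocal charges exists in the pure spinor formalism \cite{Berk}, but it does not give an S-matrix. We know of no all-order result for the scattering of the light-cone string.

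The Green--Schwarz action is not renormalizable by power counting, so it defines a quantum theory only together with a rule for its counterterms. Integrability is expected to supply this rule. As stressed recently in \cite{BKT}, no general way of implementing it has been available. Even the existence of suitable counterterms is not evident. A local term adds only a polynomial to an amplitude, while the amplitudes to be matched or cancelled have cuts and poles.

We prove that such counterterms exist. Locality of anomalies turns the production amplitudes into rational functions, and the geometry of the mass shell forbids their poles unless there are exactly six legs. The six-leg residue measures the failure of the Yang--Baxter equation at lower orders. In turn, the absence of production determines the next two-body amplitude up to a contact term. These two statements close into an induction.

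Several ingredients have earlier sources. Higher charges were used to displace wave packets in \cite{ShW,Parke}, and factorization was related to causality in \cite{Iag}. Tree-level production was removed by contact terms in \cite{Gabai}; see \cite{DP,FP} for further results, including one-loop results, in relativistic scalar theories. One-loop counterterms were fixed by integrability in \cite{dVM,RS}. Our tree-level argument follows the approach to classical scattering of \cite{ZS,RoS}.

The result is stated in Sec.~\ref{s:sum}. Sec.~\ref{s:loc} describes local vertices on the mass shell, and Sec.~\ref{s:tree} treats all tree amplitudes. In Sec.~\ref{s:two} we list properties that fix a two-body S-matrix up to local terms, and in Sec.~\ref{s:ex} we verify them for the exact S-matrix. The induction is carried out in Sec.~\ref{s:ind}. We discuss the remaining freedom in Sec.~\ref{s:con}.

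\section{Summary of results}\label{s:sum}

\paragraph{The fields.}
We use the uniform light-cone gauges with parameter $a$ on an infinite worldsheet \cite{KMRZ,FPZ,AF}. There are eight bosons and eight Majorana fermions, collectively called $\Phi$. The classical action is
\begin{equation}
\Act_{\rm cl}=\Act_2+h\,\Act_4+h^2\Act_6+\dots,\qquad h=\frac{2\pi}{\sqrt\lambda}.
\end{equation}
Here $\Act_2$ is the relativistic free action with unit mass, and $\Act_n$ is local and contains $n$ fields. Only even $n$ occur, because a central element of the manifest symmetry $SU(2)^4$ acts as $\Phi\to-\Phi$. A term with $n$ fields multiplied by $h^{n/2-1+L}$ has loop order $L$. A \emph{counterterm} is a local term with $L\ge1$. It is polynomial in derivatives and, like $\Act_4$, need not be Lorentz invariant.

\paragraph{Perturbation theory.}
All quantities are formal power series in $h$. We define Feynman integrals by BPHZ subtraction at zero momentum; other schemes differ by counterterms. We take over three standard properties of massive perturbation theory.
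\begin{enumerate}
\item \emph{Asymptotic states.} The Haag--Ruelle construction and the LSZ formulas apply to wave packets with disjoint velocity supports \cite{Hepp}.
\item \emph{The action principle} \cite{QAP}. For any local variation $\delta\Phi$,
\begin{equation}\label{qap}
\sum_j\br{\Phi(x_1)\cdots\delta\Phi(x_j)\cdots\Phi(x_m)}=-i\br{\An\,\Phi(x_1)\cdots\Phi(x_m)},
\end{equation}
where the anomaly $\An$ is an integrated local operator, equal to $\delta\Act$ plus loop corrections. If we add $h^NB$ to the action and $h^NY$ to $\delta\Phi$, then $\An$ changes at order $h^N$ by $\delta^{(0)}B+\int Y\,\delta\Act_2/\delta\Phi$. Here $\delta^{(0)}$ is the variation at $h=0$.
\item \emph{The cluster property} \cite{Hepp,Iag}. Displace the trajectories of narrow wave packets by amounts proportional to $\alpha$, so that no three of them meet. If each pair scatters elastically, the amplitude tends for $|\alpha|\to\infty$ to the product of two-body S-matrices, ordered as the collisions are. This holds because a Haag--Ruelle state is stationary while its packets are apart, and during a collision the operators creating the distant packets commute with those creating the colliding pair.
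\end{enumerate}

\paragraph{The S-matrix.}
The exact dispersion relation is uniformized by
\begin{equation}\label{disp}
\eps_j=\cosh\theta_j,\qquad \kappa_j\equiv\frac2h\sin\frac{hp_j}{2}=\sinh\theta_j,\qquad z_j=e^{\theta_j}.
\end{equation}
We write $\theta=\theta_1-\theta_2$ and
\begin{equation}
x_j=\coth\frac{\theta_j}2,\qquad v_j=e^{ihp_j/2},\qquad x_j^\pm=x_jv_j^{\pm1},
\end{equation}
and we expand in $h$ at fixed $\theta_j$. A two-body S-matrix $S(\theta_1,\theta_2)$ acts on the flavours of two particles with $\theta>0$. We denote the graded permutation by $\Pi$ and set $S_{21}=\Pi S\Pi$.

Invariance under the Hopf algebra of \cite{KMRZ}, in symmetric form, reads
\begin{equation}\label{inv}
S\,(Q\otimes U^{-1}+U\otimes Q)=(Q\otimes U+U^{-1}\otimes Q)\,S .
\end{equation}
Here $Q$ is a free one-particle supercharge at rapidity $\theta_j$. For the supercharges $\mathfrak Q$ of \cite{KMRZ} one has $U=e^{ihp/4}$, and for their conjugates $U=e^{-ihp/4}$. This equation fixes $S$ up to a scalar \cite{Beisert}. The exact S-matrix is $\Sex=S_0\,R\otimes R$. The $\mathfrak{su}(2|2)$ matrix $R$ is normalized to one on two bosons with equal indices, and
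\begin{equation}\label{S0}
S_0=e^{ih[a(p_2\eps_1-p_1\eps_2)+p_1-p_2]}\;
\frac{x_1^--x_2^+}{x_1^+-x_2^-}\;\frac{1-1/x_1^-x_2^+}{1-1/x_1^+x_2^-}\;e^{-2i\vartheta}.
\end{equation}
The phase $\vartheta$ is the strong coupling series of \cite{BHL,BES}, given in App.~\ref{a:phase}. We use the following results of \cite{AFZ,AF}, where the inverse matrix is sometimes called the S-matrix. The matrix $\Sex$ is unitary and satisfies the Yang--Baxter equation. Its expansion is $1+ih\,\mathbb T+O(h^2)$, where $\mathbb T$ is the tree-level matrix of the $a$-gauge action found in \cite{KMRZ}.

\paragraph{The result.}
Let $\partial_\pm=\partial_\tau\pm\partial_\sigma$.

\begin{theorem}
For every $a$ there are hermitian, $SU(2)^4$-invariant counterterms such that the following holds to all orders in $h$.
\begin{enumerate}
\item[(i)] All sixteen particles have the dispersion relation \eqref{disp}.
\item[(ii)] For each odd $r\ge3$ there is a local variation $\delta_r\Phi=\partial_+^r\Phi+O(h)$ with vanishing anomaly.
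\item[(iii)] There is no particle production, and every $n\to n$ amplitude is a product of two-body S-matrices.
\item[(iv)] The two-body S-matrix is $\Sex$.
\end{enumerate}
Given the lower orders, the counterterms of order $h^N$ are unique up to a local field redefinition.
\end{theorem}

In particular, scattering is invariant under the Hopf algebra to all orders. Before the new quartic counterterm is added at a given order, the two-body Feynman amplitude already agrees with the exact one up to a polynomial. All logarithms and all threshold poles are therefore reproduced by the diagrams themselves. The theorem does not say that the counterterms vanish in any particular regularization.

\section{Local vertices}\label{s:loc}

We evaluate local functionals on free relativistic waves, with all momenta incoming. A wave is labelled by $z=\eps+p$, so that $\partial_\pm$ acts as $iz^{\pm1}$ and $z<0$ describes an outgoing particle. We measure a fermionic wave by the amplitude of one chiral component. This differs from the unit-normalized mode by a factor $z^{1/2}$.

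The free equations eliminate the other chiral component and all mixed derivatives. A functional with $n$ fields then becomes a graded-symmetric tensor whose entries are Laurent polynomials in $z_1,\dots,z_n$, and every such tensor arises in this way. Total derivatives form the ideal $(P_1,P_{-1})$, where
\begin{equation}
P_r=\sum_{i=1}^n z_i^{\,r}.
\end{equation}
For even $n$ we define two subsets of $(\mathbb C^*)^n$,
\begin{equation}
X_n=\{P_1=P_{-1}=0\},\qquad Z_n=\{P_1=P_3=P_5=\dots=0\}.
\end{equation}
On $Z_n$ the polynomial $\prod_i(t-z_i)$ is even in $t$, so the $z_i$ form pairs $(z,-z)$. Thus $Z_n\subset X_n$ is the locus of elastic scattering, and its dimension is $n/2$.

For $n=4$, eliminating $z_4$ gives the equation
\begin{equation}\label{X4}
(z_1+z_2)(z_1+z_3)(z_2+z_3)=0 .
\end{equation}
Hence $X_4=Z_4$ has three smooth components. They meet transversally in pairs, and there are no triple points because $z_i\neq0$.

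For $n\ge6$ the variety $X_n$ is irreducible. To see this, put $A=\sum_{i\ge3}z_i$ and $B=\sum_{i\ge3}z_i^{-1}$. Where $z_1+z_2\neq0$, the variables $z_{1,2}$ are the roots of $t^2+At+A/B$. The discriminant $A(AB-4)/B$ is not a square, so this open set is irreducible. Its complement $\mathbb C^*\times X_{n-2}$ has dimension $n-3$, which is too small to contain a component. The differentials of $P_{\pm1}$ are dependent only where all $z_i^2$ coincide, a set of codimension at least three in $X_n$. By Serre's criterion the complete intersection $X_n$ is therefore reduced and normal.

Consequently, local functionals modulo the free equations of motion are exactly the graded-symmetric polynomial tensors on $X_n$. Physical real momenta are Zariski dense in each component, so such a tensor is determined by its physical values.

\begin{lemma}\label{l:div}
Let $n\ge6$, and let $\An_r$, $r=3,5,\dots$, be polynomial tensors on $X_n$ with $P_s\An_r=P_r\An_s$. If $n=6$, assume also that $\An_3$ vanishes on $Z_6$. Then $\An_r=P_rB$ for a polynomial tensor $B$.
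\end{lemma}

\begin{proof}
The rational tensor $B=\An_r/P_r$ does not depend on $r$, so it is regular outside $Z_n$. On a normal variety it suffices to exclude poles in codimension one. For $n\ge8$ the codimension $n/2-2$ of $Z_n$ is at least two.

For $n=6$ the equations $P_{\pm1}=P_3=0$ make all odd elementary symmetric functions vanish, so they define $Z_6$. At a point $(\pm z_1,\pm z_2,\pm z_3)$ their Jacobian has a minor proportional to the Vandermonde determinant of $z_1^2,z_2^2,z_3^2$. Hence $P_3$ has a simple zero on each component of $Z_6$, which the zero of $\An_3$ cancels.
\end{proof}

\section{Absence of particle production at tree level}\label{s:tree}

The induction must not change the classical action. For this we need the following fact, which includes the fermions.

\begin{lemma}\label{l:tree}
All tree amplitudes of $\Act_{\rm cl}$ with $n\ge6$ legs vanish at generic points of $X_n$.
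\end{lemma}

\subsection{The Lax connection}

Let $A=\mathfrak g^{-1}d\mathfrak g$ be the $\mathfrak{psu}(2,2|4)$ current, with $\mathbb Z_4$ components $A^{(m)}$. On solutions the connection
\begin{equation}
L=A^{(0)}+wA^{(1)}+w^{-1}A^{(3)}+\omega A^{(2)}+k\,{*A^{(2)}},\qquad \omega\pm k=w^{\pm2},
\end{equation}
is flat for all $w$ \cite{BPR}. In the light-cone parametrization \cite{FPZ,AF}, $A$ depends on the longitudinal coordinates only through their derivatives. The gauge conditions and the Virasoro constraints express these derivatives and the worldsheet metric as local series in $\Phi$, with no linear terms. So $L$ is a local function of $\Phi$.

To linear order, with $*d\tau=d\sigma$ and $*d\sigma=d\tau$,
\begin{equation}
\mathfrak g=e^{\tau\ft}(1+\xi_1+\xi_2+\xi_3),\qquad
\ft=\tfrac i2\,{\rm diag}(1,1,-1,-1\,|\,1,1,-1,-1).
\end{equation}
The matrix $\ft$ has grade two, and $\xi_m$ has grade $m$. The eigenvalues $\pm i/2$ of $\ft$ split a supermatrix into four blocks. The bosons $\xi_2$ and the $\kappa$-fixed fermions $\xi_{1,3}$ are block off-diagonal. The $\mathbb Z_4$ automorphism reverses $\ft$, so each $\xi_m$ is determined by its $(-+)$ block. The linear part of $L_\sigma$ is
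\begin{equation}
\ell=\omega\,\partial_\sigma\xi_2+k\,\partial_\tau\xi_2+w\,\partial_\sigma\xi_1+w^{-1}\partial_\sigma\xi_3 .
\end{equation}
The $w^3$ term of the flatness condition is the Dirac equation $\partial_-\xi_1+[\ft,\xi_3]=0$. For a free wave $e^{i(\omega\tau+k\sigma)}$ it gives $(\xi_3)_{-+}=w^{-2}(\xi_1)_{-+}$, and therefore
\begin{equation}\label{inj}
\ell_{-+}=2i\omega k\,(\xi_2+w^{-1}\xi_1)_{-+}.
\end{equation}
For $\omega k\neq0$ this vanishes only if the wave does.

\subsection{Multi-wave solutions}

Superpose $n-1$ free waves with nilpotent amplitudes and solve the field equations recursively,
\begin{equation}
\Phi=\sum_{I}\Phi_I\,e^{i(K_{I\tau}\tau+K_{I\sigma}\sigma)},\qquad I\subset\{1,\dots,n-1\},
\end{equation}
where $K_I$ is the total momentum of the waves in $I$. Denote the full set by $\bullet$. The coefficient $\Phi_\bullet$ has a pole when $K_\bullet$ reaches the mass shell. Its residue is a free wave whose polarization is the $n$-point tree amplitude. At a generic point of $X_n$ with $n\ge6$, all other $\Phi_I$ are regular and $K_{I\sigma}\ne K_{\bullet\sigma}$ for $I\neq\bullet$.

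Apply to $L$ a unipotent gauge transformation with $(-+)$ block $\mathcal U=\sum_I\mathcal U_Ie^{iK_I\cdot x}$. The $(-+)$ block of the new connection $L'$ is
\begin{equation}
\mathcal R=d\,\mathcal U+L_{-+}+L_{--}\mathcal U-\mathcal UL_{++}-\mathcal UL_{+-}\mathcal U .
\end{equation}
Flatness gives $d\mathcal R+L'_{--}\wedge\mathcal R+\mathcal R\wedge L'_{++}=0$. A curvature proportional to the unit matrix would not affect this equation. The vacuum connection is $(\omega\,d\tau+k\,d\sigma)\ft$. So if $\mathcal R_J=0$ for all proper subsets $J$ of $I$, then
\begin{equation}\label{comp}
(K_{I\tau}-\omega)\,\mathcal R_{I\sigma}=(K_{I\sigma}-k)\,\mathcal R_{I\tau}.
\end{equation}
Moreover, $\mathcal U_I$ enters $\mathcal R_{I\sigma}$ only through the term $i(K_{I\sigma}-k)\,\mathcal U_I$.

Keep $K_\bullet$ slightly off shell. Choose $w$ so that $k=K_{\bullet\sigma}$ and $\omega$ is close to $K_{\bullet\tau}$. For $I\neq\bullet$ we can solve $\mathcal R_{I\sigma}=0$ recursively for $\mathcal U_I$, and \eqref{comp} gives $\mathcal R_{I\tau}=0$. These $\mathcal U_I$ stay regular on shell.

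For $I=\bullet$, equation \eqref{comp} gives $\mathcal R_{\bullet\sigma}=0$, and $\mathcal U_\bullet$ drops out of this relation. It therefore expresses $\ell_{-+}[\Phi_\bullet]$ through the regular quantities $\Phi_I$ and $\mathcal U_I$ with $I\ne\bullet$. Hence $\ell_{-+}$ annihilates the residue of $\Phi_\bullet$, and the residue is zero by \eqref{inj}. This proves Lemma~\ref{l:tree}.

\section{Two-body scattering}\label{s:two}

We consider four properties of a series $S=1+O(h)$, each understood order by order.

\begin{description}
\item[(A) Analyticity.] Each coefficient is a finite sum $\sum_mz_2^mf_m(\theta)$. The $f_m$ are holomorphic for $0<\Imag\theta<\pi$ and are bounded there by $Ce^{b|\theta|}(\sin\Imag\theta)^{-b}$ for some $C,b$.
\item[(C) Crossing.] $S(\theta_1+i\pi,\theta_2)^\times=S_{21}(\theta_2,\theta_1)$ for $-\pi<\Imag\theta<0$. The operation $\times$ exchanges the incoming and outgoing legs of particle 1, as it does for a local vertex.
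\item[(T) Threshold behaviour.] The matrix $\K=\theta\,(S-1)(S+1)^{-1}$ is holomorphic at $\theta=0$, and there $\K=\Pi\K=\K\Pi$.
\item[(U) Elastic unitarity.] The boundary values at real $\theta\ne0$ obey
$S_{21}(\theta_2,\theta_1)=S(\theta_1,\theta_2)^\dagger=S(\theta_1,\theta_2)^{-1}$.
\end{description}

Any hermitian local action with even vertices and dispersion relation \eqref{disp} gives an S-matrix with properties (A), (C), (T) and the first equality in (U). We recall the derivation in App.~\ref{a:feyn}. The second equality in (U) requires the absence of production.

\begin{lemma}\label{l:two}
Let $S$ and $S'$ have these four properties through order $h^N$ and agree through order $h^{N-1}$. Then the coefficient $d$ of $h^N$ in $S'-S$ is the Born amplitude of a hermitian local quartic vertex.
\end{lemma}

\begin{proof}
Define
\begin{equation}
\Delta=\begin{cases}-4i\sinh\theta\;d(\theta_1,\theta_2), & 0<\Imag\theta<\pi,\\
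\phantom{-}4i\sinh\theta\;d_{21}(\theta_2,\theta_1), & -\pi<\Imag\theta<0.\end{cases}
\end{equation}
Regard $\Delta$ as a four-leg tensor at the point $(z_1,z_2,-z_1,-z_2)$ of $X_4$, with fermions normalized as in Sec.~\ref{s:loc}. It is holomorphic where $z_1/z_2$ is not real. It is invariant under the permutation $(12)(34)$ of the legs by construction, and under $(13)$ by (C).

Since the lower orders agree, (U) gives $d(\theta_1,\theta_2)+d_{21}(\theta_2,\theta_1)=0$ for real $\theta\neq0$. So $\Delta$ has no discontinuity there and continues holomorphically. For the same reason $\K'-\K=\frac12h^N\theta\,d+O(h^{N+1})$. By (T), $\Delta$ is also holomorphic at $\theta=0$, where
\begin{equation}\label{glue}
\Delta=\Pi\Delta=\Delta\Pi .
\end{equation}
Crossing transfers these statements to negative $z_1/z_2$. Thus $\Delta$ is holomorphic on $(\mathbb C^*)^2$, and the bound in (A) makes it a Laurent polynomial.

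The permutations $(12)(34)$ and $(13)$ generate the stabilizer of our component of $X_4$. Graded permutations therefore define $\Delta$ unambiguously on the other two components. Two components meet where $z_1=z_2=-z_3=-z_4$, up to a permutation, and \eqref{glue} says that the two definitions agree there. The intersections in \eqref{X4} are transversal and pairwise, so we obtain a polynomial tensor on all of $X_4$. By Sec.~\ref{s:loc} it comes from a local vertex, which can be taken hermitian by (U).
\end{proof}

\section{Comparison with the exact S-matrix}\label{s:ex}

Property (U) of $\Sex$ is known \cite{AFZ}. We now verify the other three.

\paragraph{Analyticity.}
Let $c_j=\cosh\frac{\theta_j}2$ and $s_j=\sinh\frac{\theta_j}2$. For $\mu,\nu=\pm1$ define
\begin{align}
\br{\mu\nu}&=s_1s_2\,(x_2^\nu-x_1^\mu)=s_1c_2v_2^\nu-c_1s_2v_1^\mu,\nonumber\\
[\mu\nu]&=c_1c_2\Bigl(1-\frac1{x_1^\mu x_2^\nu}\Bigr)=c_1c_2-s_1s_2v_1^{-\mu}v_2^{-\nu},
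\end{align}
and put $D=\br{-+}$. Take Beisert's ten coefficients in the form given in Sec.~6 of \cite{KMRZ} and divide them by the first. Using $x_j^+-x_j^-=2ihc_j^2$, they become $\hat A=1$ and
\begin{align}
\hat B&=1-\frac{2[+-]\br{--}}{[++]D},&
\hat C&=\frac{h\kappa_1\kappa_2\br{--}}{v_1v_2[++]D},\nonumber\\
\hat E&=\hat D+\frac{2[-+]\br{++}}{[--]D},&
\hat F&=\frac{h\kappa_1\kappa_2v_1v_2\br{++}}{[--]D},\label{coef}\\
\hat D&=-\frac{\br{+-}}D,\quad \hat G=\frac{\br{++}}D,&
\hat L&=\frac{\br{--}}D,\quad \hat H=\hat K=\frac{ih\kappa_1\kappa_2}{2D}.\nonumber
\end{align}
The entries of $R$ are linear combinations of these, multiplied by constant phases and integer powers of $e^{ihp_j/4}$ \cite{AFZ,AF}.

Each order of $p_j$ and $v_j$ is a polynomial in $\kappa_j$. At $h=0$ we have $\br{\mu\nu}=\sinh\frac\theta2$ and $[\mu\nu]=\cosh\frac\theta2$. So each order of $R$, and of $S_0e^{2i\vartheta}$, is a Laurent polynomial in $z_j^{1/2}$ divided by a power of $\sinh\theta$. App.~\ref{a:phase} shows that each order of $\vartheta$ has the same form, apart from terms linear in $\theta$, and is regular at $\theta=0$. This proves (A).

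\paragraph{Crossing.}
The free supercharges are local quadratic charges, so $Q(\theta_1+i\pi)^\times=-Q(\theta_1)$. Also $U_1\to U_1^{-1}$ under crossing. Crossing \eqref{inv} then shows that $\Sex(\theta_1+i\pi,\theta_2)^\times$ obeys the same linear equations as $\Sex^{-1}$. The two are therefore proportional, and it suffices to compare one element.

We take two bosons $Y_{1\dot1}$, whose antiparticle is $Y_{2\dot2}$. With a bar denoting $\theta_1\to\theta_1+i\pi$, which sends $x_1^\pm\to1/x_1^\pm$, the condition is $S_0\bar S_0\,\bar t^{\,2}=1$, where $t=(1-\hat B)/2$. By \eqref{S0} and \eqref{coef} it follows from Janik's equation \cite{Janik,BHL},
\begin{equation}\label{janik}
e^{i(\vartheta+\bar\vartheta)}=\frac{x_2^-}{x_2^+}\;\frac{x_1^--x_2^+}{x_1^+-x_2^+}\;\frac{1-1/x_1^-x_2^-}{1-1/x_1^+x_2^-}.
\end{equation}
We prove this equation for the formal series in App.~\ref{a:phase}.

\paragraph{Threshold behaviour.}
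The expansion of $\Sex$ has poles of growing order at $\theta=0$, and we must show that they cancel in $\K$. Fix a real $\theta_1+\theta_2\ne0$, so that exchanging the particles means $\theta\to-\theta$. Let $\kappa$ be the common value of $\kappa_j$ at $\theta=0$.

First consider one $\mathfrak{su}(2|2)$ factor, with projectors $\PP_\pm=\frac12(1\pm\Pi)$. By \eqref{coef}, the matrix $\N=D\,\Pi R$ is holomorphic near $\theta=h=0$. Unitarity of $R$ gives $\N(-\theta)\N(\theta)=D(\theta)D(-\theta)$. From \eqref{inv}, $R=1$ at $h=0$ and $R=\Pi$ at $\theta=0$. Hence, to first order in $\theta$ and $h$,
\begin{equation}
D=\tfrac12(\theta+ih\kappa^2),\qquad \N=\tfrac12(\theta\,\Pi+ih\kappa^2).
\end{equation}
Let $\theta_*=-ih\kappa^2+O(h^2)$ be the zero of $D$. The matrices
\begin{equation}
E_\pm=\frac{\N(\mp\theta_*)\,\PP_\pm}{ih\kappa^2}=\PP_\pm+O(h)
\end{equation}
satisfy $\N(\pm\theta_*)E_\pm=0$. Therefore
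\begin{equation}
G(\theta)=\tfrac12(E_++E_-)+\tfrac12\,\N(-\theta)\Bigl(\frac{E_+}{D(-\theta)}+\frac{E_-}{D(\theta)}\Bigr)
\end{equation}
is holomorphic, and it equals $1$ at $h=0$. Multiplying by $\N(\theta)/D(\theta)$ gives
\begin{equation}
\Pi R(\theta)\,G(\theta)=G(-\theta)\Bigl(\PP_++\frac{D(-\theta)}{D(\theta)}\,\PP_-\Bigr).
\end{equation}

Now return to the full S-matrix. Since $D(-\theta)=-\br{+-}$, equation \eqref{S0} has the form $S_0=-e^{i\varphi}D(\theta)/D(-\theta)$. Here $\varphi=O(h)$ is odd in $\theta$ and regular at $\theta=0$. It follows that
\begin{equation}\label{jost}
\Pi\,\Sex=-F(-\theta)F(\theta)^{-1},
\end{equation}
where, with $\PP_{\mu\nu}=\PP_\mu\otimes\PP_\nu$,
\begin{equation}
F=e^{-i\varphi/2}\,(G\otimes G)\bigl[D(-\theta)\PP_{++}+\PP_{+-}+\PP_{-+}+D(\theta)\PP_{--}\bigr].
\end{equation}
Multiplying $F$ on the right by an even invertible matrix does not change \eqref{jost}. So we may take $F=\theta\,\Pi_++\Pi_-+O(h)$, where $\Pi_\pm=\frac12(1\pm\Pi)$ for the full permutation. Separating even and odd parts gives
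\begin{align}
F(\theta)-\Pi F(-\theta)&=(\theta\,\Pi_++\Pi_-)H_1,\nonumber\\
F(\theta)+\Pi F(-\theta)&=(\Pi_++\theta\,\Pi_-)H_2,
\end{align}
with $H_{1,2}$ regular and $H_1=2+O(h)$. Then
\begin{equation}
\K=-(\Pi_++\theta\,\Pi_-)\,H_2H_1^{-1}\,(\Pi_++\theta\,\Pi_-),
\end{equation}
which proves (T).

\paragraph{A one-loop check.}
For two bosons $Y_{1\dot1}$, the term of order $h^2$ linear in $\theta$ should be $\theta(T_s-T_u)/2\pi i$. Here $T_s$ is the square of the tree amplitude, and $T_u$ is the sum of squares in the crossed channel, continued back. The $a=\frac12$ amplitudes of \cite{KMRZ} give
\begin{equation}
T_s=\frac{(p_1+p_2)^4}{4\sinh^2\theta},\qquad T_u=T_s-\frac{2p_1^2p_2^2\cosh\theta}{\sinh^2\theta}.
\end{equation}
The result $-ip_1^2p_2^2\,\theta\cosh\theta/(\pi\sinh^2\theta)$ agrees with the corresponding term of $-2i\vartheta$ obtained from \eqref{rho}.

\section{Conserved charges and counterterms}\label{s:ind}

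We now prove the theorem. Let $\An_r$ be the anomaly \eqref{qap} of $\delta_r$. Suppose the action and the variations have been chosen so that, through order $h^{N-1}$:
\begin{itemize}
\item near the mass shell, the propagator differs by regular terms from the free one with $p$ replaced by $\kappa(p)$;
\item $\delta_r$ acts on one-particle states as $(iz)^r$, and $\An_r=0$, for all odd $r\geq3$;
\item $S=\Sex$.
\end{itemize}
For $N=1$ this holds with $\delta_r=\partial_+^r$. We extend these statements to order $h^N$. At that order $\An_r$ is a local functional with at most $2N+2$ fields, inserted in the free theory.

\subsection{Two legs}

The denominators of all Feynman integrals are Lorentz invariant. The self-energy at order $h^N$ is therefore a sum of polynomials in the momentum $k^\mu$, multiplied by functions of $k^2$ that are analytic near $k^2=1$. Its Taylor polynomial in $k^2-1$ is local. A quadratic counterterm thus gives the propagator the required form. In the same way, the one-particle matrix element of $\delta_r\Phi$ is a polynomial on the mass shell. We set it to the required value by adding a linear term to $\delta_r\Phi$.

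Now take \eqref{qap} with two fields. The poles on the left cancel, because $r$ is odd. On the right we have $G_0\An_rG_0$, where $G_0$ is the free propagator and only the quadratic part of $\An_r$ contributes. This is a rational function without poles, hence a polynomial. So the quadratic part of $\An_r$ is bilinear in the free equations of motion. We cancel it by adding to $\delta_r\Phi$ a linear term that vanishes on shell.

\subsection{Four and more legs}

Let $\mathbf Q_r$ multiply an asymptotic state by the sum of $z^r$ over its particles. LSZ reduction of \eqref{qap} shows that the commutator of $\mathbf Q_r$ with the scattering operator $\mathbb S$ is, at order $h^N$, the Born matrix element of $\An_r$. For the connected $n$-leg matrix element $M_n$ this reads
\begin{equation}\label{ward}
P_r\,M_n=h^N\An_{r,n}\,\delta(P_1)\,\delta(P_{-1})+O(h^{N+1}).
\end{equation}
Here $\An_{r,n}$ is the polynomial tensor on $X_n$ defined by $\An_r$, with constant factors absorbed. Adding a vertex $h^NB$ to the action changes it by $P_rB$.

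For $n=4$, energy and momentum conservation force $P_r=0$. Hence $\An_{r,4}=0$. For $n\ge6$, multiplying \eqref{ward} by $P_s$ gives
\begin{equation}
P_s\An_{r,n}=P_r\An_{s,n}.
\end{equation}
To apply Lemma~\ref{l:div} it remains to show that $\An_{3,6}$ vanishes on $Z_6$.

\subsection{The Yang--Baxter equation}

Choose three narrow, disjoint rapidity intervals, close enough to one another that all processes lie below the production thresholds. Let $f$ and $f'$ be smooth three-particle wave functions with one particle in each interval, and define
\begin{equation}
I(\alpha)=\br{f'|\,e^{-i\alpha\mathbf Q_3}\,\mathbb S\,e^{i\alpha\mathbf Q_3}|f}.
\end{equation}
The derivative of $I$ is a matrix element of $[\mathbf Q_3,\mathbb S]$. Only $\An_{3,6}$ contributes to it, since the two-leg and four-leg anomalies vanish. The $\alpha$ dependence is $e^{i\alpha P_3}$, and $P_{\pm1},P_3$ are independent functions on the support. Integrating over $\alpha$ gives
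\begin{equation}\label{yb}
I(+\infty)-I(-\infty)=c\,h^N\!\int\bar f'f\,\An_{3,6}\,\delta(P_1)\delta(P_{-1})\delta(P_3)+O(h^{N+1}),
\end{equation}
with $c\neq0$ and the usual phase space measure.

The operator $e^{i\alpha\mathbf Q_3}$ shifts the trajectory of particle $j$ by an amount proportional to $\alpha\,dz_j^3/dp_j$. Three shifted trajectories meet only if the vectors $(z_j^{-1},z_j,z_j^3)$ are linearly dependent, which is impossible for distinct rapidities. They therefore form a triangle of size proportional to $|\alpha|$, whose orientation changes with the sign of $\alpha$. By the cluster property, the left side of \eqref{yb} is, up to a sign, the matrix element of
\begin{equation}
S_{12}S_{13}S_{23}-S_{23}S_{13}S_{12}.
\end{equation}
The coefficient of $h^N$ in $S$ cancels from this difference at order $h^N$. The lower coefficients are those of $\Sex$, which obeys the Yang--Baxter equation. So \eqref{yb} vanishes through order $h^N$ for all $f$ and $f'$. Thus $\An_{3,6}$ vanishes on an open set of real points of one component of $Z_6$. Being polynomial and graded-symmetric, it vanishes on all of $Z_6$.

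Lemma~\ref{l:div} now gives $\An_{r,n}=P_rB_n$ for $6\le n\le2N+2$, with $B_n$ polynomial and independent of $r$. We add the vertices $-h^NB_n$ to the action. They are hermitian and $SU(2)^4$-invariant because the anomalies are. By \eqref{ward}, $B_{2N+2}$ is a tree amplitude of $\Act_{\rm cl}$ at generic momenta, so it is zero by Lemma~\ref{l:tree}. All vertices actually added therefore have positive loop order.

Every $\An_{r,n}$ now vanishes on $X_n$. By Sec.~\ref{s:loc}, the remaining anomaly has the form $h^N\!\int Y_r\,\delta\Act_2/\delta\Phi$, with $Y_r$ local and at least cubic. Subtracting $h^NY_r$ from $\delta_r\Phi$ makes $\An_r=O(h^{N+1})$ for all $r$. It does not change the one-particle matrix elements at order $h^N$.

\subsection{The two-body amplitude}

The charges $\mathbf Q_r$ are now conserved through order $h^N$, and this implies (U). Some care is needed, because amplitudes in two dimensions can be singular at coinciding velocities.

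Let $|\psi\rangle=|f\rangle_{\rm in}-|Sf\rangle_{\rm out}$, where $f$ is a two-particle wave packet. Suppose that the matrix elements $\br{0|\Phi\cdots\Phi|\psi}$ first become nonzero at order $h^m$ with $m\le N$. At this order they obey the free equations of motion and commutation relations, since interaction terms multiply lower orders. They are therefore given by $n$-particle wave functions. These are distributions on the whole $n$-particle mass shell, including coinciding velocities.

As functions of all $n+2$ momenta, these distributions are annihilated by every $P_r$, so they are supported on $Z_{n+2}$. That set contains no $2\to n$ kinematics for $n\neq2$. The component with $n=2$ vanishes by the definition of $\psi$. This is a contradiction, so all the matrix elements are $O(h^{N+1})$. Taking the overlap with another in-state gives $S^\dagger S=1$ through order $h^N$.

Lemma~\ref{l:two} now applies to $S$ and $\Sex$. It provides a quartic vertex $h^NB_4$ whose addition makes them equal at order $h^N$. We can average it over $SU(2)^4$. For $N=1$ no vertex is needed, since the tree amplitudes agree, so this too is a counterterm. It changes the anomaly by $P_rB_4$, which vanishes on $X_4$ and is absorbed into $\delta_r\Phi$ as before. This completes the induction and proves (i), (ii) and (iv).

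\subsection{Factorization and uniqueness}

All anomalies vanish, so $M_n$ is supported on $Z_n$ and there is no production. For any number of particles, the function $I(\alpha)$ is now constant. As $\alpha\to\infty$ no three trajectories meet, and every pair scatters elastically. The cluster property then gives the product of two-body S-matrices, which proves (iii).

Finally, take two actions that satisfy the theorem and agree through order $h^{N-1}$. They have the same dispersion relation and the same amplitudes. Their difference at order $h^N$ therefore vanishes on every $X_n$. By Sec.~\ref{s:loc} it equals $\int Y\,\delta\Act_2/\delta\Phi$ for a local $Y$, and the redefinition $\Phi\to\Phi-h^NY$ removes it. \qed

\section{Conclusions and discussion}\label{s:con}

The light-cone Green--Schwarz action has a local, integrable quantization whose S-matrix is the conjectured one to all orders. The proof also gives the rule for the counterterms. For six or more legs one subtracts the production amplitude, which is a polynomial. For four legs one subtracts the polynomial difference from $\Sex$.

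The same argument shows how much of the S-matrix is forced. Suppose other counterterms give the dispersion relation \eqref{disp}, no production, and the symmetry \eqref{inv}. Then $S=e^{i\eta}\Sex$ for a scalar $\eta$. Apply Lemma~\ref{l:two} to its first nonzero coefficient $\eta_N$. It shows that $\eta_N\sinh\theta$ is a Laurent polynomial. A multiple of the unit matrix can obey \eqref{glue} only if it is zero, so this polynomial vanishes at $z_1=z_2$, and by crossing at $z_1=-z_2$. Hence $\eta_N$ is itself a Laurent polynomial. It is antisymmetric by (U) and odd in each variable by (C).

Multiplying by such a phase preserves the Yang--Baxter equation and all four properties; in Sec.~\ref{s:ex} it only changes $\varphi$. We can therefore iterate, and we find
\begin{equation}\label{cdd}
\eta=\sum_{r<s\ {\rm odd}}b_{rs}(h)\,(z_1^rz_2^s-z_1^sz_2^r),
\end{equation}
with finitely many terms at each order in $h$. Conversely, our induction realizes every real phase of this form with $b_{rs}=O(h^2)$. These are the analogues of the CDD deformations of \cite{SZ}.

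The terms of $\vartheta$ proportional to $\zeta(3),\zeta(5),\dots$ are of the form \eqref{cdd}. They are compatible with the worldsheet theory, but the conditions used here do not select them. We also have not constructed the generators of $\mathfrak{psu}(2,2|4)$ that are broken by the vacuum. It would be interesting to know whether their conservation fixes the $b_{rs}$. Finite worldsheets and effects beyond perturbation theory lie outside our analysis. An extension to other AdS backgrounds would have to deal with unequal masses and massless modes.

\appendix

\section{Analytic properties of Feynman amplitudes}\label{a:feyn}

The arguments here are standard \cite{Sym,Luscher}. We give them to show that derivative vertices and the dispersion relation \eqref{disp} do not affect them. Write $S=1+iM/J$, where $M$ is the amputated four-point function at momenta $(k_1,k_2,-k_1,-k_2)$ and
\begin{equation}
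J=4\eps_1\eps_2\Bigl(\frac{d\eps_1}{dp_1}-\frac{d\eps_2}{dp_2}\Bigr)=4\sinh\theta\,\bigl(1+O(h^2)\bigr).
\end{equation}
The corrections in the bracket are Laurent polynomials. The Jacobian $J$ is odd under exchange of the particles and under crossing.

\paragraph{The cut plane.}
All vertices are even, so every graph for $M$ is one-particle irreducible. In Feynman parameters $\alpha_e$, a graph is a sum of polynomials in $k_1^\mu,k_2^\mu$ multiplied by integrals of negative powers of
\begin{equation}
\Xi=\sum_e\alpha_e-a_1k_1^2-a_2k_2^2-2a_{12}\,k_1\cdot k_2 .
\end{equation}
By Kirchhoff's theorem, $a_1y_1^2+a_2y_2^2+2a_{12}y_1y_2$ is the minimum of $\sum_e\alpha_ey_e^2$ over all routings of real currents $y_1,y_2$ between the corresponding legs. In an irreducible graph a unit current can be split between two paths with no common line. Hence $0\le a_1,a_2\le\frac14\sum_e\alpha_e$ and $|a_{12}|\le\sqrt{a_1a_2}$.

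The BPHZ subtractions, written as Taylor remainders \cite{BZ}, make the integrals absolutely convergent. They only scale down the parameters inside $a_1,a_2,a_{12}$, so the bounds persist. On the relativistic mass shell we obtain
\begin{equation}
\Xi=\Xi_0\,(1-y\cosh\theta),\qquad \Xi_0\ge\tfrac12\sum_e\alpha_e,\qquad -1\le y\le1 .
\end{equation}
Expanding the exact mass shell in $h$ only adds Laurent polynomial factors and further powers of $1/\Xi$.

The inequality $|1-y\cosh\theta|\ge\frac12\sin^2\Imag\theta$ now gives (A). The scalar integrals are single-valued functions of $\cosh\theta$ in the plane cut along $(-\infty,-1]$ and $[1,\infty)$. The graded symmetry of the four-point function then gives (C). These integrals are real between the cuts, which for a hermitian action gives the first equality in (U).

\paragraph{The threshold.}
Write the four-point function as a sum of chains of two-particle irreducible kernels, joined by pairs of full propagators. After Wick rotation in the centre-of-mass frame, each leg of a kernel carries an imaginary energy close to one near threshold. A cut through a kernel with net flow one has at least two lines, and a cut with net flow two has at least four. By the max-flow min-cut theorem, the imaginary energy can be routed with about one half or less on each line. The kernels are therefore analytic near threshold for all real Euclidean relative momenta.

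The only singularities come from the pinch of the two propagators joining adjacent kernels. At fixed total momentum, the energy of two particles is even in their relative momentum $q$ and has a nondegenerate minimum at $q=0$. After the energy integration, the pinching part of a link has the form
\begin{equation}
\int dq'\,\frac{f(q')}{q^2-q'^2+i0}=\text{analytic}-\frac{i\pi}{2q}\bigl[f(q)+f(-q)\bigr],
\end{equation}
with $f$ analytic at $q'=0$. This identity may be expanded in $h$ at fixed $q$. The last term is the two-particle phase space contribution. Summing the chains gives
\begin{equation}
M=K+\frac{i}{2J}\,KM,\qquad (S-1)(S+1)^{-1}=\frac{iK}{2J}.
\end{equation}
Here $K$ is the value at $q'=q''=q$ of a function $K(q',q'')$ that is analytic near zero. Bose and Fermi statistics give $K(-q',q'')=\Pi K(q',q'')$ and $K(q',-q'')=K(q',q'')\Pi$. This proves (T).

\section{The dressing phase}\label{a:phase}

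Let $g=1/2h$, and let $\nabla_jf=f(x_j^+)-f(x_j^-)$. The phase of \cite{BHL,BES} is $\vartheta=\nabla_1\nabla_2\sum_{n\ge0}g^{1-n}\chi_n$, where
\begin{equation}
\chi_n=-\sum_{\substack{1\le j<l\\ l-j\ {\rm odd}}}\beta^{(n)}_{jl}\bigl(x_1^{-j}x_2^{-l}-x_2^{-j}x_1^{-l}\bigr).
\end{equation}
The coefficients are $\beta^{(0)}_{jl}=\delta_{l,j+1}/jl$, $\beta^{(1)}_{jl}=-2/[\pi(l^2-j^2)]$ and, for $n\geq 2$,
\begin{equation}
\beta^{(n)}_{jl}=\frac{\zeta(n)\,\gamma_n(l+j)\,\gamma_n(l-j)}{(-2\pi)^n\,\Gamma(n-1)},\qquad
\gamma_n(m)=\frac{\Gamma\bigl(\frac{m+n-1}2\bigr)}{\Gamma\bigl(\frac{m-n+3}2\bigr)} .
\end{equation}
The function $\gamma_n$ is a polynomial with $\gamma_n(-m)=(-1)^n\gamma_n(m)$.

\paragraph{Singularities.}
Put $\D_j=-x_j\partial_{x_j}=\kappa_j\partial_{\theta_j}$ and $\rho_n=-\D_1\D_2\chi_n$. With $p_j$ held fixed under the derivatives,
\begin{equation}\label{sines}
\vartheta=\frac{2\sin(hp_1\D_1/2)}{\D_1}\;\frac{2\sin(hp_2\D_2/2)}{\D_2}\;\sum_ng^{1-n}\rho_n .
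\end{equation}
Only finitely many terms contribute at each order in $h$. The first two functions are
\begin{equation}\label{rho}
\rho_0=\frac{x_1-x_2}{x_1x_2(x_1x_2-1)},\qquad
\rho_1=\frac{\kappa_1\kappa_2}{2\pi}\,\frac{\theta\cosh\theta-\sinh\theta}{\sinh^2\theta}.
\end{equation}
The first is a geometric series. To check the second, apply $\D_2^2-\D_1^2$, which is injective on antisymmetric series in $1/x_1,1/x_2$. Both the series and the closed form give $-\kappa_1\kappa_2\sinh(\theta_1+\theta_2)/2\pi$.

For $n\ge2$, $\chi_n$ is obtained by applying a polynomial in $\D_1,\D_2$ to
\begin{equation}
\frac{x_2}{(x_1x_2-1)(x_2^2-1)}=\frac{\kappa_2\,(z_1-1)(z_2-1)}{4\,(z_1+z_2)}
\end{equation}
and antisymmetrizing. So its only poles in $(\mathbb C^*)^2$ are at $z_1=-z_2$. The function $\rho_0$ has additional simple poles at $x_j=0$, where $\kappa_j=0$. The operators $\D_j$ do not raise their order, and the factor $p_j$ in \eqref{sines} cancels them. This proves the statement used in Sec.~\ref{s:ex}.

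\paragraph{Crossing.}
Let $u_j=x_j^\pm+1/x_j^\pm\mp i/2g$ and $y=ig(u_1-u_2)$. It is shown in Sec.~3.4 of \cite{BHL} that the $n=1$ term solves the part of \eqref{janik} that is odd under crossing, for the continuation $\theta_1\to\theta_1+i\pi$. After the $n=0$ term given in Sec.~3.5 of \cite{BHL} is subtracted, the remaining condition is
\begin{equation}\label{even}
\sum_{n\ge2}g^{1-n}\,\nabla_1\nabla_2\bigl[\chi_n(x_1,x_2)+\chi_n(1/x_1,x_2)\bigr]
=iy\log\Bigl(1-\frac1{y^2}\Bigr)+\frac i2\log\frac{y+1}{y-1}.
\end{equation}
The individual terms on the left were evaluated in \cite{BHL} up to $n=12$. We evaluate them for all $n$.

Expand $\chi_n$ in $1/x_2$, and drop terms independent of $x_1$, since $\nabla_1$ annihilates them. The polynomial $\beta^{(n)}_{jl}$ is even in $j$. So the rational function $\sum_{j\ge1}\beta^{(n)}_{jl}x_1^{-j}$, summed over $l-j$ odd, adds up with its image under $x_1\to1/x_1$ to a constant. Also $\beta^{(n)}_{lj}=(-1)^n\beta^{(n)}_{jl}$. For odd $n$, the coefficient of $x_2^{-l}$ in $-\chi_n$ is exactly this rational function, and the contribution to \eqref{even} vanishes.

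For even $n$, that coefficient is $2\sum_{1\le j<l}\beta^{(n)}_{jl}x_1^{-j}$ minus the same rational function. The bracket in \eqref{even} is then
\begin{equation}
-2\sum_{l\geq1}\sum_{\substack{|j|<l\\ l-j\ {\rm odd}}}\beta^{(n)}_{jl}\,x_1^{j}x_2^{-l}
=\frac{2\zeta(n)\,\Gamma(n-1)}{(2\pi)^n\,W^{n-1}},\qquad W=x_1+\frac1{x_1}-x_2-\frac1{x_2}.
\end{equation}
To verify this, write $W=-x_2(1-x_1/x_2)(1-1/x_1x_2)$ and expand both factors by the binomial theorem. The term of orders $m,m'$ has $j=m-m'$ and $l=n-1+m+m'$. Its coefficient in $-\Gamma(n-1)^2W^{1-n}$ is
\begin{equation}
\frac{\Gamma(m+n-1)\,\Gamma(m'+n-1)}{m!\,m'!}=\gamma_n(l+j)\,\gamma_n(l-j),
\end{equation}
and the right side vanishes for the remaining values of $j$.

For even $n$ the Bernoulli numbers satisfy $2\zeta(n)/(2\pi)^n=-i^nB_n/n!$. The sum over $n$ of the brackets is therefore $i\mu(igW)$, where
\begin{equation}
\mu(y)=\sum_{n\ge2}\frac{B_n}{n(n-1)\,y^{n-1}}
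\end{equation}
is Stirling's series. The left side of \eqref{even} becomes $i[2\mu(y)-\mu(y+1)-\mu(y-1)]$. The formal identity $\mu(y)-\mu(y+1)=(y+\frac12)\log(1+1/y)-1$ turns this into the right side, which completes the proof of \eqref{janik}.

\end{document}
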